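\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}

\begin{document}
{\def\thefootnote{}\footnotetext{\textbf{Keywords}: integrable connections, Hodge classes, asymptotically holomorphic bundles, symplectic submanifolds.\\
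\textbf{AMS classification}: 32L05, 14C30, 53D35, 32Q60.}}
\begin{center}
{\LARGE\bf Asymptotically $\db$-coherent complexes and Hodge classes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent\textbf{Résumé.} Sur une variété kählérienne compacte, une classe réelle est de type $(p,p)$ si et seulement si elle est limite de classes $k^{-p}\ch_p(E_k)$, où les $E_k$ sont des fibrés hermitiens de rang fixe dont la courbure vérifie $F=O(k)$ et $F^{0,2}=o(k)$. Nous démontrons ce résultat dans le cadre presque kählérien et nous en déduisons une extension du théorème de Donaldson aux classes de Hodge de tout degré.
\medskip

\noindent\textbf{Abstract.} On a compact Kähler manifold, a real class is of type $(p,p)$ if and only if it is a limit of classes $k^{-p}\ch_p(E_k)$, where the $E_k$ are Hermitian bundles of fixed rank whose curvature satisfies $F=O(k)$ and $F^{0,2}=o(k)$ uniformly. The topological types of the $E_k$ can be prescribed, and the result holds on almost Kähler manifolds. We deduce an extension of Donaldson's theorem to Hodge classes of all degrees. For instance, a rational class $\alpha$ of middle degree $2p$ on a polarized projective manifold is a Hodge class if and only if, for one fixed $N$, positive multiples of $\alpha+N\omega^p$ are dual to smooth $J'$-holomorphic submanifolds for compatible $J'$ arbitrarily $C^0$-close to the complex structure.

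\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

By the theorem of Koszul and Malgrange \cite{KM}, a smooth vector bundle has a holomorphic structure exactly when it has a connection with $F^{0,2}=0$. Pali \cite{Pa} extended this description to coherent analytic sheaves by means of finite smooth resolutions, and a formalism of the same kind now describes the whole derived category \cite{Blo,BSW}. These results recognize an analytic object once an integrable connection is given. They leave open the global question of which topological classes carry one. The Chern character has to be a sum of classes of type $(p,p)$. On projective manifolds the sufficiency of this condition, up to multiples, is the Hodge conjecture, and on Kähler manifolds it is false \cite{Vo}. We do not decide the Hodge conjecture. We solve the asymptotic form of the question, in which $F^{0,2}$ is only required to be negligible compared with the natural size of $F$, the rank being fixed. In this form the Hodge condition is the only obstruction, in all degrees and on all compact Kähler or almost Kähler manifolds.

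For classes of degree two the problem is linear. The corresponding line bundles are the starting point of Donaldson's construction of symplectic hypersurfaces \cite{Do1}, and of the work of Laeng \cite{Lae} and Popovici \cite{Po} on transcendental Kähler classes. Sums and tensor products of these bundles reach the algebra generated by $H^{1,1}$. Auroux \cite{Au1}, Muñoz, Presas and Sols \cite{MPS} and Lê \cite{Le} reach other classes by twisting a \emph{fixed} bundle with a high power of a positive line bundle. The normalized classes of their submanifolds tend to a multiple of $\omega^p$, so Hodge theory plays no role in those constructions. In the other direction, Lawson \cite{Law} related the Hodge conjecture to the asymptotic mass of integral cycles, which gives no pointwise control. The problem here is to keep an arbitrary $(p,p)$-class at leading order while obtaining uniform estimates.

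As in \cite{Pa}, we work with finite complexes of smooth bundles. A local complex subvariety cannot be cut off, but its Koszul complex can: one multiplies the differential by a slowly varying function. We arrange a large number of such complexes so that they end on a much coarser scale than the one on which they are packed. Joining their ends is then a topological problem. We solve it with the quantitative obstruction theory of \cite{CDMW,Ma} and the idea of spectral sections from \cite{MP}. The resulting complex has unbounded rank, and an asymptotic version of the syzygy construction replaces it by one bundle of bounded rank. The last section passes from bundles to submanifolds by Donaldson's transversality method.

\section{Asymptotically holomorphic bundles on almost Kähler manifolds}

Let $(X,\omega,J)$ be a compact connected almost Kähler manifold of real dimension $2n$. Thus $\omega$ is symplectic and $J$ is a compatible almost complex structure. We write $g$ for the associated metric and $g_k=kg$. All bundles are smooth, Hermitian, of finite rank, and carry a unitary connection $\nabla$ with $(0,1)$-part $\db$ and curvature $F$. A bundle $E$ \emph{represents} a topological class $\xi\in K(X)$ if $[E]-\xi\in\Z$.

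Most objects will depend on a large integer $k$, and the positive constants $C,c,C_j$ will not. For a sequence of tensors $s$ and of numbers $t_k$ we write
\[
s=\OO(t_k)\qquad\text{if}\qquad |\nabla^js|_{g_k}\le C_jt_k\quad\text{for every }j\ge0 .
\]
Homomorphisms are always measured in the operator norm.

\begin{definition}
Let $\eps=(\eps_k)$ satisfy $k^{-1/2}\le\eps_k\to0$. A sequence of bundles is \emph{$\eps$-holomorphic} if $F=\OO(1)$ and $F^{0,2}=\OO(\eps)$. A sequence of homomorphisms $\phi$ is \emph{$\eps$-holomorphic} if $\phi=\OO(1)$ and $\db\phi=\OO(\eps)$.
\end{definition}

In the fixed metric this gives $|F|_g\le Ck$ and $|F^{0,2}|_g\le C\eps_kk$. The classical example is obtained from integral classes at bounded distance from $k[\omega]$. They give line bundles $L=L_k$ such that
\begin{equation}\label{L}
\tfrac{i}{2\pi}F_L-k\omega\quad\text{is bounded in }C^\infty(X,g).
\end{equation}
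We fix such a sequence, with $\frac{i}{2\pi}F_L=k\omega$ whenever $k[\omega]$ is integral.

Let $H^{p,p}_J\subset H^{2p}(X,\R)$ be the space of classes of closed real forms of type $(p,p)$ with bounded measurable coefficients. If $J$ is integrable, this is the usual space of real $(p,p)$-classes. Here is the main result.

\begin{theorem}\label{main}
Let $\xi_k\in K(X)$ be such that $k^{-p}\ch_p(\xi_k)$ converges to a class $\alpha_p\in H^{2p}(X,\R)$ for $1\le p\le n$. The following conditions are equivalent.
\begin{enumerate}
\item[(A)] $\alpha_p\in H^{p,p}_J$ for every $p$.
\item[(B)] For large $k$, the class $\xi_k$ is represented by a bundle $E_k$, of rank independent of $k$, with
\[
\sup_X|F|_g=O(k),\qquad \sup_X|F^{0,2}|_g=o(k).
\]
\end{enumerate}
If they hold, the sequence $E_k$ can be taken $\eps$-holomorphic, where
\begin{equation}\label{eps}
\eps_k=k^{-\gamma}+\max_p\big\|k^{-p}\ch_p(\xi_k)-\alpha_p\big\|^{1/(2p)},
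\qquad \gamma=\frac1{8n(2n+1)} .
\end{equation}
\end{theorem}

Since $\ch K(X)$ is a lattice in $H^{\rm even}(X,\R)$, any real classes $\alpha_p$ occur, even with $\ch_p(\xi_k)=k^p\alpha_p+O(1)$. For rational classes one can use the Adams operations, which satisfy $\ch_p(\psi^k\xi)=k^p\ch_p(\xi)$.

\begin{corollary}\label{adams}
Let $X$ be a compact Kähler manifold and $\xi\in K(X)$. Then $\ch(\xi)$ is a sum of Hodge classes if and only if, for large $k$, the class $\psi^k\xi$ is represented by a bundle of fixed rank with $|F|_g\le Ck$ and $|F^{0,2}|_g\le Ck^{1-\gamma}$.
\end{corollary}

\noindent\textbf{Counterexample.} The last estimate cannot be replaced by $F^{0,2}=0$. Voisin \cite{Vo} constructed a complex torus with a nonzero Hodge class $\alpha$ of degree four, on which all coherent sheaves have $c_1=c_2=0$. Take $\xi$ with $\ch(\xi)$ a nonzero multiple of $\alpha$. Corollary \ref{adams} applies, but none of the bundles that it produces has an integrable connection.
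\medskip

The intermediate objects of the proof are modelled on the finite smooth resolutions of \cite{Pa}. A condition on small eigenvalues takes the place of a bound on the ranks.

\begin{definition}
An \emph{asymptotically $\db$-coherent complex}, or \emph{$\eps$-coherent complex}, is a sequence of complexes
\[
0\to E^0\xrightarrow{\ v\ }E^1\xrightarrow{\ v\ }\cdots\xrightarrow{\ v\ }E^q\to0
\]
of $\eps$-holomorphic bundles and homomorphisms such that, at each point, $vv^*+v^*v$ has at most $\nu$ eigenvalues smaller than $c$. Here $q$, $\nu$ and $c>0$ are independent of $k$, while the ranks may tend to infinity. Its \emph{class} is $\sum(-1)^i[E^i]$.
\end{definition}

Theorem \ref{main} has the following geometric consequence. We identify homology and cohomology by Poincaré duality, and we give $X\times\PP^e$ the sum of $k\omega$ and the Fubini--Study form, with the associated metric.

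\begin{theorem}\label{cycles}
Let $1\le p\le n$ and $\alpha\in H^{p,p}_J$. There are integers $N,e\ge1$ and, for large $k$, closed symplectic submanifolds $Z_k\subset X\times\PP^e$ of real dimension $2(n-p)$ with the following properties.
\begin{enumerate}
\item[(A)] Their tangent spaces are within $Ck^{-\gamma}$ of complex subspaces, and their second fundamental forms are bounded.
\item[(B)] The image of $[Z_k]$ in $X$ is $k^p(\alpha+N[\omega]^p)+O(k^{p-1})$. There is no error term if $\alpha$ and $[\omega]$ are rational and $k$ is sufficiently divisible.
\item[(C)] If $n\le2p+1$, the projection embeds $Z_k$ in $X$. Its image is $J_k$-holomorphic for a smooth compatible $J_k$ with $|J_k-J|\le Ck^{-\gamma}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{hodge}
Let $X$ be projective, $\omega$ a rational Kähler form, and $n\le2p+1$. A class $\alpha\in H^{2p}(X,\Q)$ is a Hodge class if and only if there is an integer $N$ with the following property. For every $\eta>0$ there is a compatible $J'$ with $|J'-J|<\eta$ such that a positive multiple of $\alpha+N[\omega]^p$ is the class of a closed $J'$-holomorphic submanifold of $X$.
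\end{corollary}

The point is that $N$ does not depend on $\eta$. The range $n\le2p+1$ contains the middle degree, to which the Hodge conjecture can be reduced \cite{Th}.

\section{Idea of the proof of Theorem \ref{main} in the integrable case}

This section is only a guide and is not used afterwards. Let $\Omega$ be the standard volume form of $\C^p$. A smooth closed real $(p,p)$-form can be written
\[
\Theta=\sum_a\pm\rho_a\,w_a^*\Omega ,
\]
where $\rho_a\ge0$ and $w_a:X\to\C^p$ is holomorphic on $\{\rho_a>0\}$. For large $\lambda$, call a \emph{layer} the preimage under $\lambda w_a$ of a translate of $\Z[i]^p$. On average a layer carries the form $\lambda^{2p}w_a^*\Omega$. We keep the $j$-th layer on the set $\{\lambda\rho_a>j\}$. Together the layers then carry $\lambda^{2p+1}\Theta$, so we take $\lambda^{2p+1}=k^p$.

There are about $\lambda$ layers in each family. If the translates are well distributed, neighbouring sheets are at distance $\lambda^{-1-1/(2p)}=k^{-1/2}$. On the other hand, only a bounded number of layers are ending near any given point, and each has period $\lambda^{-1}$, which is much larger than $k^{-1/2}$.

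We replace each layer by a Koszul complex and switch off its differential near its end. What remains there is a bounded number of bundles which vary on the scale $\lambda^{-1}$. Any bundle of this kind is $\eps$-holomorphic, so the complex structure is irrelevant for joining them. The obstruction is a class in $K^1$ whose density is $\sum\pm d\rho_a\wedge w_a^*\Omega=d\Theta=0$.

\section{The complete proof of Theorem \ref{main}}

In the first five steps we fix $1\le p\le n$. We put $\T=\C^p/\Z[i]^p$, so that $\int_\T\Omega=1$. We also fix a smooth function $\chi:\R\to[0,1]$ which vanishes on $(-\infty,1/4]$ and equals $1$ on $[3/4,\infty)$.

\subsection{First step: decomposition of a closed form of type $(p,p)$}

\begin{lemma}\label{dec}
There are a finite set $I=I'\sqcup I''$ and signs $\sigma_a$, $a\in I$, with the following property. For every class in $H^{p,p}_J$ and every small $\delta>0$ there are smooth maps $\rho_a:X\to[0,\infty)$ and $w_a:X\to\C^p$ such that
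\[
\Theta=\sum_{a\in I}\sigma_a\rho_a\,w_a^*\Omega
\]
is closed and represents the class, and
\begin{gather*}
|\nabla^j\rho_a|_g+|\nabla^jdw_a|_g\le C_j\delta^{-j}\qquad(j\ge0),\\
|\db w_a|_g\le C\delta\ \text{ on }\{\rho_a>0\}\quad(a\in I'),\qquad\qquad
\rho_a\le C\delta\quad(a\in I'').
\end{gather*}
The constants do not depend on $\delta$.
\end{lemma}

\begin{proof}
Let $\Theta_0$ be a bounded closed representative of type $(p,p)$. Choose vector fields $X_i$ spanning $TX$, and let $\phi_t$ be the time-one flow of $\sum t_iX_i$. Let $\Theta$ be the average of $\phi_{\delta t}^*\Theta_0$ against a fixed smooth compactly supported probability density in $t$. This form is closed and cohomologous to $\Theta_0$. The averaging is a mollification on the scale $\delta$, so $|\nabla^j\Theta|\le C_j\delta^{-j}$. Since $d\phi_{\delta t}$ commutes with $J$ up to $O(\delta)$, the components of $\Theta$ of type other than $(p,p)$ are $O(\delta)$.

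Take a maximal $\delta$-separated set of points $x$ and a partition of unity $\chi_x$ subordinate to the balls $B(x,2\delta)$, with $|\nabla^j\chi_x|\le C_j\delta^{-j}$. Colour the points with a number of colours independent of $\delta$, so that the balls $B(x,4\delta)$ of one colour are disjoint. On $B(x,4\delta)$ let $z_x$ be normal coordinates which are complex linear at $x$. Then $|\db z_x|\le C\delta$.

The real $(p,p)$-covectors on $\C^n$ have a basis $\ell_i^*\Omega$, with $\ell_i:\C^n\to\C^p$ complex linear \cite[Ch.~III, \S1]{De}. Hence on $B(x,4\delta)$
\[
\Theta=\sum_if_{x,i}\,(\ell_iz_x)^*\Omega+\Theta_x,\qquad|\Theta_x|\le C\delta,
\]
and the $j$-th derivatives of $f_{x,i}$ and $\Theta_x$ are $O(\delta^{-j})$. Fix a colour and an index $i$. Cutting off the maps $\ell_iz_x$ between the radii $3\delta$ and $4\delta$ and adding them, we get a global map $w$. Its coefficient $\sum_x\chi_xf_{x,i}$ is the difference of the nonnegative functions $\sum_x\chi_x(C+f_{x,i})$ and $\sum_xC\chi_x$. These terms make up $I'$.

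The remainder $\sum_x\chi_x\Theta_x$ is a $2p$-form of size $O(\delta)$. Fix an embedding of $X$ in a Euclidean space. The remainder is then a sum of forms $f\,w^*\Omega$, where $w$ runs over the coordinate projections to $\R^{2p}=\C^p$, and $f$ is obtained from the remainder by a fixed bundle map. Writing $f=(C\delta+f)-C\delta$ gives $I''$.
\end{proof}

\subsection{Second step: obstruction theory with Lipschitz bounds}

The next lemma is a simple case of the results of Chambers, Dotterrer, Manin and Weinberger \cite{CDMW} and of Manin \cite{Ma}. We include the argument in the form that we need. Every simplex carries its standard metric.

\begin{lemma}\label{obs}
Let $Y$ be a closed simply connected Riemannian manifold and $d$ an integer. For each $j\le d$, assume that either $\pi_j(Y)$ is finite, in which case put $\eta_j=0$, or $\pi_j(Y)$ has rank one and a closed $j$-form $\eta_j$ has a nonzero period on it.

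Let $Z$ be a finite simplicial complex of dimension at most $d$ and $Z_0$ a subcomplex. Let $f:Z\to Y$ be Lipschitz, and $C_0$-Lipschitz on the simplices of $Z_0$. Assume that each cochain $\Delta\mapsto\int_\Delta f^*\eta_j$ is within $C_0$ of the coboundary of a real cochain vanishing on $Z_0$. Then $f$ is homotopic relative to $Z_0$ to a map which is $C$-Lipschitz on every simplex, with $C$ depending only on $Y$, the $\eta_j$, $d$ and $C_0$.
\end{lemma}

\begin{proof}
By Stokes' formula the hypothesis is preserved by Lipschitz homotopies relative to $Z_0$. Suppose that $f$ already has a uniform Lipschitz bound on the $(j-1)$-skeleton. By the Arzelà--Ascoli theorem, null-homotopic maps $\partial\Delta^j\to Y$ with a given Lipschitz bound have extensions with a uniform Lipschitz bound. Choose such an extension $f_\Delta$ of $f|_{\partial\Delta}$ for each $j$-simplex $\Delta$, with $f_\Delta=f$ on $Z_0$.

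Let $o(\Delta)\in\pi_j(Y)$ be the difference between $f|_\Delta$ and $f_\Delta$. The real cochain $\int_o\eta_j$ is at bounded distance from the coboundary of a relative real cochain. The periods of $\eta_j$ on $\pi_j(Y)$ form a lattice in $\R$, unless $\pi_j(Y)$ is finite. By rounding we therefore find a relative $(j-1)$-cochain $b$ with values in $\pi_j(Y)$ such that $o-db$ takes its values in a fixed finite set.

There is a homotopy of $f$ relative to $Z_0$, with the same values on the $(j-1)$-skeleton at both ends, which changes $o$ into $o-db$. After this homotopy, $f|_\Delta$ is homotopic relative to $\partial\Delta$ to the sum of $f_\Delta$ and one of finitely many fixed spheres. This sum has a uniformly Lipschitz representative. Homotopy extension completes the induction.
\end{proof}

For every $\Lambda\ge1$, the manifold $(X,\Lambda^2g)$ has a triangulation whose simplices are uniformly bi-Lipschitz to standard ones, namely an edgewise subdivision of a fixed smooth triangulation \cite{EG}. The same follows for $X\times[0,1]$ with the metric $\Lambda^2g+dt^2$.

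We call a map $f$ on $X$ \emph{$\Lambda$-slow} if $|\nabla^jdf|_g\le C_j\Lambda^{j+1}$ for all $j\ge0$. By mollification, a $C\Lambda$-Lipschitz map to a fixed closed manifold can be approximated, within any fixed distance, by a $\Lambda$-slow map.

\begin{lemma}\label{slow}
If $\|\ch_j(\xi_k)\|\le C(\eps_k\sqrt k)^{2j}$ for all $j\ge1$, then $\xi_k$ is represented by an $\eps$-holomorphic bundle of rank $n+1$.
\end{lemma}

\begin{proof}
Represent $\xi_k$ by a map to $Y=\Gr(n+1,2n+2)$. In degrees at most $2n$, the homotopy groups of $Y$ are those of $BU$ and are detected by the Chern character. Put $\Lambda=\eps_k\sqrt k$. The harmonic representatives of the classes $\ch_j(\xi_k)$ are bounded for $\Lambda^2g$. By Lemma \ref{obs} we may take the map $\Lambda$-slow. The pullback of the tautological bundle then has $F=\OO(\eps^2)$.
\end{proof}

\subsection{Third step: the model complex on the torus}

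\begin{lemma}\label{model}
Let $\sigma=\pm1$, $m_0\ge1$ and $q=p+1$. There are a smooth field $P$ of orthogonal projections of $\C^b$ on $\T$, with range $M^0$, and trivial bundles $M^1,\dots,M^q$, such that
\[
\ch(M^0)=\rk M^0+\sigma m_0[\Omega]
\]
and the following holds. Let $\nabla^0$ be the connection $Pd$ on $M^0$ and $d$ on the other $M^i$. For all $R\ge1$ and $y\in\T$ there are unitary connections $\nabla^0+A$ on the $M^i$ and a differential $v$ on $M^\bullet$ such that, for the metric $R^2|dz|^2$ and uniformly in $R,y$:
\begin{enumerate}
\item[(i)] $A$ and $v$ are bounded with all their derivatives;
\item[(ii)] $A\wedge A$ and $(d^{\nabla^0}\!A)^{0,2}$ are $O(R^{-1})$ with all their derivatives, and $\db v=0$ for $\nabla^0+A$;
\item[(iii)] $v$ is exact away from $y$, and $vv^*+v^*v\ge c$ at distance at least $1$ from $y$.
\end{enumerate}
The same holds after adding constant projections to $P$ and enlarging $M^1$.
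\end{lemma}

\begin{proof}
On $\C/\Z[i]$ take the Hermitian holomorphic line bundle with a section vanishing simply at $0$ and nowhere else. The sum $\mathcal N$ of its $p$ pullbacks to $\T$ has a holomorphic section $s$ whose only zero is a transverse zero at $0$. The Koszul complex $\bigwedge^\bullet\mathcal N$ has Chern character $(-1)^p[\Omega]$. Let $\mathcal K^\bullet$ be the sum of $m_0$ copies of it, placed in degrees $0,\dots,p$ or $1,\dots,p+1$ so that its Chern character is $\sigma m_0[\Omega]$.

Put $G^q=G^{-1}=0$. Choose smooth bundles $G^{q-1},\dots,G^0$ successively so that
\[
M^i=\mathcal K^i\oplus G^i\oplus G^{i-1}
\]
is trivial for $i\ge1$. Trivialize these bundles unitarily, and embed $M^0$ isometrically in a trivial bundle. This gives $P$ and the formula for $\ch(M^0)$.

First let $y=0$, and put
\[
\varphi=\tfrac12\log(1+|Rs|^2),\qquad\vartheta=(\db-\partial)\varphi .
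\]
On $\bigwedge^l\mathcal N$ use the Chern connection plus $l\vartheta$, and the differential $v=e^{-\varphi}Rs\wedge\cdot$. Then $\db v=(\vartheta^{0,1}-\db\varphi)v=0$, and
\[
vv^*+v^*v=\frac{|Rs|^2}{1+|Rs|^2}.
\]
On the two copies of $G^i$ use one fixed connection, and let $v$ be the identity from the first copy to the second. This proves (iii).

For $R^2|dz|^2$, the derivatives of positive order of $Rs$ are bounded. Hence $v$ and $\vartheta$ are bounded with all their derivatives. We have $A=A_0+Q\vartheta$, where the $1$-form $A_0$ and the endomorphism $Q$ do not depend on $R$. Thus $A_0$ and $\nabla^0Q$ are $O(R^{-1})$ with all their derivatives. Since $\vartheta\wedge\vartheta=0$ and $d\vartheta=2\partial\db\varphi$, we obtain (i) and (ii).

For general $y$, translate the construction, and identify the translated bundles with the $M^i$ by $\nabla^0$-parallel transport along a segment of bounded length in $\C^p$. The tensors $A_0,Q$ then vary in a bounded subset of $C^\infty(\T)$. For the last assertion, add a trivial summand to $G^0$.
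\end{proof}

We denote by $P^0$ and $v^0$ the values of $P$ and $v$ at a fixed point $z\ne0$, for $R=1$ and $y=0$. So $v^0$ is a constant exact differential on the range of $P^0$ and $M^1,\dots,M^q$.

\subsection{Fourth step: joining the ends of the layers}

Let $\widetilde T=(\T\times\R)^I$, with coordinates $(z_a,\tau_a)$, and let $T$ be the torus $\widetilde T/\Z^I$. Put
\[
\Xi_0=\sum_a\sigma_a\tau_a\,z_a^*\Omega,\qquad \Xi=d\Xi_0 .
\]
The form $\Xi$ descends to $T$ and has integral periods. Let $\Sp$ be the unit sphere of dimension $2p+1$, with a volume form $\vol$ of integral one. We use two theorems of Serre \cite{Se}: the other homotopy groups of an odd-dimensional sphere are finite, and every integral class of odd degree on a finite complex has a positive multiple which is pulled back from the generator of a sphere. Thus there are an integer $m_0\ge1$, a smooth map $\mu:T\to\Sp$ and a form $\zeta$ on $T$ with
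\begin{equation}\label{mu}
\mu^*\vol=m_0\Xi+d\zeta .
\end{equation}

Now let $\alpha\in H^{p,p}_J$. Set
\begin{equation}\label{par}
\lambda=k^{p/(2p+1)},\qquad R=\lambda^{1/(2p)},\qquad\delta=R^{-1/2},\qquad\Lambda=\lambda/\delta .
\end{equation}
Then
\begin{equation}\label{par2}
\lambda R=\sqrt k,\qquad \Lambda=\delta\sqrt k,\qquad\delta\le\delta^{1/(2p)}\le k^{-\gamma}.
\end{equation}
Apply Lemma \ref{dec} to $\alpha/m_0$, with this $\delta$. Let $W_a:X\to\T$ be $\lambda w_a$ modulo the lattice. Put $\widetilde\Phi=(W_a,\lambda\rho_a)_a:X\to\widetilde T$, and let $\Phi$ be its projection to $T$. The map $\Phi$ is $\Lambda$-slow, and $\widetilde\Phi^*\Xi_0=k^p\Theta$.

\begin{lemma}\label{null}
The map $\mu\circ\Phi$ has a homotopy to the constant $\mu(0)$ which is $C$-Lipschitz for the metric $\Lambda^2g+dt^2$ on $X\times[0,1]$.
\end{lemma}

\begin{proof}
Replacing $\lambda$ by $(1-t)\lambda$ in the definition of $\Phi$ gives a first null-homotopy $f$. By \eqref{mu}, the form $f^*\vol$ has a primitive which restricts to $m_0k^p\Theta+\Phi^*\zeta$ at $t=0$ and to zero at $t=1$. We work modulo differentials of forms whose restrictions to both ends vanish. As $d\Theta=0$,
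\[
f^*\vol\equiv-m_0k^p\,dt\wedge\Theta+d\big((1-t)\Phi^*\zeta\big).
\]
The last term is bounded for $\Lambda^2g+dt^2$.

Consider the maps $X\times[0,1]\to\Sp$ equal to $\mu(0)$ on both ends. Their classes form a subgroup of
\[
H^{2p+1}(X\times[0,1],X\times\{0,1\};\R)=H^{2p}(X,\R),
\]
and this subgroup is a full lattice by Serre's theorem. Concatenate $f$ with such a map whose class is at bounded distance from $m_0k^p[\Theta]$. For the new null-homotopy, the pullback of $\vol$ is equivalent to a form which is bounded for $\Lambda^2g+dt^2$. Lemma \ref{obs} now applies, with $Z_0=X\times\{0,1\}$.
\end{proof}

Let $P_a,P_a^0,M_a^\bullet,v_a^0$ be given by Lemma \ref{model} for $\sigma_a$ and $m_0$, with a common value of $b$. Let $H$ be the Hilbert sum of blocks $H_{a,j}=\C^b$, for $a\in I$ and $j\in\Z$. On $X$ we put
\[
t_{a,j}=\lambda\rho_a-j .
\]

\begin{proposition}\label{glue}
After adding fixed constant projections to the $P_a$ and $P^0_a$, there are an integer $B$ independent of $k$ and a $\Lambda$-slow field $\Pi$ of orthogonal projections of $H$ on $X$ with the following properties.
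\begin{enumerate}
\item[(i)] Where $|t_{a,j}|\ge B$, the block $H_{a,j}$ is invariant under $\Pi$. On this block, $\Pi=P_a\circ W_a$ if $t_{a,j}\ge B$, and $\Pi=P_a^0$ if $t_{a,j}\le-B$.
\item[(ii)] Let $E^0$ be the range of $\Pi$ in the sum of the blocks with
\begin{equation}\label{range}
-B\le j\le\lambda\max\rho_a+B .
\end{equation}
Then $\ch_p(E^0)=k^p\alpha+O(\Lambda^{2p})$, and $\ch_i(E^0)=O(\Lambda^{2i})$ for $i\ne0,p$.
\end{enumerate}
\end{proposition}

\begin{proof}
We construct $\Pi$ once, on a compact space independent of $k$, and then pull it back. It is a spectral section in the sense of Melrose and Piazza \cite{MP}.

\emph{The parameter space.} For an integer $l$, let $Y\subset T\times\Sp^{l-1}$ be the set of $(\theta,x_1,\dots,x_{l-1})$ such that consecutive points of the sequence
\[
\mu(\theta),\ x_1,\ \dots,\ x_{l-1},\ \mu(0)
\]
are at distance at most $2$. Here $\Sp^{l-1}$ is a product of $l-1$ spheres. Define $Y'$ in the same way with distance at most $1$. It is a compact subset of the interior of $Y$. Broken geodesics show that the composite $Y\to T\to\Sp$ is null-homotopic.

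Evaluate the homotopy of Lemma \ref{null} at the times $i/l$, and mollify the resulting maps. For a large $l$ independent of $k$, we obtain a $\Lambda$-slow lift $\Psi:X\to Y'$ of $\Phi$. Put $\widetilde Y=Y\times_T\widetilde T$. The map $\widetilde\Phi$ lifts $\Psi$ to $\widetilde Y$.

\emph{The obstruction.} On $\widetilde Y$, let $h$ be the self-adjoint operator on $H$ with blocks
\[
P_a^0+\chi(\tau_a-j)\big(P_a(z_a)-P_a^0\big).
\]
The group $\Z^I$ acts on $H$ by shifting the blocks. Let $\mathcal A$ be the $C^*$-algebra of equivariant norm-continuous maps from $\widetilde Y$ to the bounded operators on $H$. Let $\mathcal I$ be the ideal of those with compact values. Then $h\in\mathcal A$ and $h^2-h\in\mathcal I$, so $h$ defines a projection $\dot h$ in $\mathcal A/\mathcal I$. In the exact sequence
\[
K_0(\mathcal A)\to K_0(\mathcal A/\mathcal I)\to K_1(\mathcal I),
\]
the image of $[\dot h]$ is, up to sign, $[e^{2\pi ih}]$; see \cite[\S9.3]{Bla}. We claim that this image is zero.

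For $0\le\tau_a\le1$, let $u_a$ be the block $(a,0)$ of $e^{2\pi ih}$. It equals $1$ outside $1/4\le\tau_a\le3/4$. So $u=\bigoplus u_a$ is a unitary matrix function on $T$. The segment from $P_a^0$ to $P_a$ is homotopic, through self-adjoint paths with fixed ends, to the broken segment passing through $0$. Hence $u_a$ is the Bott suspension of $[P_a]-[P_a^0]$, and $\ch(u)=\pm m_0[\Xi]$. The Chern character is injective on the $K$-theory of a torus. By \eqref{mu}, the class $[u]$ is therefore pulled back by $\mu$ from $K^1(\Sp)$. It follows that $[u]=0$ in $K^1(Y)$.

For each $a$, embed $\C^b$ in $H$ as the block $H_{a,j}$ when $1/4\le\tau_a-j\le3/4$, and rotate it into the next block on the intervals in between. These equivariant isometries define a homomorphism $C(Y,M_{b|I|}(\C))\to\mathcal I$ which sends $u-1$ to $e^{2\pi ih}-1$. This proves the claim.

\emph{The projection.} By exactness, $\dot h\oplus1\oplus0$ is homotopic to the image of a projection over $\mathcal A$, for identity and zero matrices of sufficiently large size. Homotopic projections are conjugate by a unitary in the identity component, and such a unitary lifts. So $\dot h\oplus1\oplus0$ lifts to a projection. The extra summands amount to adding constant projections to $P_a$ and $P_a^0$. After this change there is a projection $\Pi_0\in\mathcal A$ with $\Pi_0-h\in\mathcal I$.

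Since $Y$ is compact, near $Y'$ we can approximate $\Pi_0-h$ within $1/4$ by a smooth equivariant self-adjoint $h'$ which involves only the blocks with $|\tau_a-j|<B$, for some integer $B\ge1$. Let $\Pi$ be the spectral projection of $h+h'$ for $(1/2,\infty)$. It is smooth and equivariant, and it equals $h$ on the other blocks. Its pullback to $X$ is $\Lambda$-slow and satisfies (i).

\emph{The Chern character.} Write $\ch^+$ for the Chern--Weil forms of positive degree of a field of projections. Near a point of $\widetilde Y$ lying over $Y'$, choose integers $j_a$ with $j_a-1<\tau_a-B$. Let $\Pi'$ be the restriction of $\Pi$ to the blocks with $j\ge j_a$. It is constant on all but finitely many of them, so we can form
\[
\eta=\ch^+(\Pi')-\sum_a(\tau_a-j_a)\,z_a^*\ch^+(P_a).
\]
Lowering $j_a$ by one adds the same form to both terms. Thus $\eta$ does not depend on the $j_a$. It is $\Z^I$-invariant, and so descends to a neighbourhood of $Y'$. On $X$ we may take $j_a=-B$, which gives
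\[
\ch^+(E^0)=\sum_a(\lambda\rho_a+B)\,W_a^*\ch^+(P_a)+\Psi^*\eta .
\]
Write $\ch^+(P_a)=\sigma_am_0\Omega+d\beta_a$ on $\T$. Up to an exact form, $\lambda\rho_a\,dW_a^*\beta_a$ equals $-\Phi^*(d\tau_a\wedge z_a^*\beta_a)$. Therefore $\ch^+(E^0)$ is cohomologous to $m_0k^p\Theta+\Psi^*\eta'$, where $\eta'$ is independent of $k$. The form $\Psi^*\eta'$ is closed, and its component of degree $2i$ is $O(\Lambda^{2i})$. This proves (ii).
\end{proof}

\subsection{Fifth step: construction of the asymptotically $\db$-coherent complex}

\begin{proposition}\label{complex}
Let $\alpha\in H^{p,p}_J$ and $\eps_k\ge k^{-\gamma}$. There is an $\eps$-coherent complex whose class is represented by the bundle $E^0$ of Proposition \ref{glue}.
\end{proposition}

\begin{proof}
We use only the blocks \eqref{range}. Put
\[
R_a=R\quad(a\in I'),\qquad R_a=\delta^{1/(2p)}R\quad(a\in I'').
\]
By Lemma \ref{dec}, there are at most $CR_a^{2p}$ indices $j$ for each $a$. So we can choose points $y_{a,j}\in\T$ which, for fixed $a$, are $c$-separated in the metric $R_a^2|dz|^2$. Let $A_{a,j}$ and $v_{a,j}$ be given by Lemma \ref{model} for $R_a$ and $y_{a,j}$.

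For $i\ge1$, let $E^i$ be the trivial bundle $\bigoplus_{a,j}W_a^*M_a^i$. Start from the connection $\Pi d$ on $E^0$, the connection $d$ on the other $E^i$, and the zero differential. By Proposition \ref{glue}(i), the block $(a,j)$ is a parallel orthogonal summand of $E^\bullet$ on the set $\{|t_{a,j}|>B\}$. It equals $W_a^*M_a^\bullet$ where $t_{a,j}>B$, and it is constant where $t_{a,j}<-B$. On this summand, add to the connection the form
\[
\chi(t_{a,j}-B)\,W_a^*A_{a,j},
\]
and take as differential
\[
v=\chi(t_{a,j}-B-1)\,W_a^*v_{a,j}+\chi(-t_{a,j}-B)\,v_a^0 .
\]
These expressions vanish where $|t_{a,j}|\le B+1/4$. They therefore define smooth unitary connections and a smooth differential on all of $X$, and $v^2=0$.

Near any point, the complex is an orthogonal sum of individual blocks and of a residual summand of bounded rank. Operator norms can be estimated on each summand separately. The residual summand has zero differential. Its curvature is $\OO(\eps^2)$, because $\Pi$ is $\Lambda$-slow and $\Lambda\le\eps\sqrt k$.

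Consider an individual block. The differentials of the cut-off functions are $\OO(\eps)$, for the same reason. This settles the case $t_{a,j}<-B$. If $t_{a,j}>B$, then $\rho_a>0$, since $j\ge-B$. Regard $W_a$ as a map from $(X,g_k)$ to $(\T,R_a^2|dz|^2)$. Lemma \ref{dec} and \eqref{par2} give, on $\{\rho_a>0\}$,
\begin{equation}\label{W}
dW_a=\OO(1),\qquad\db W_a=\OO(\eps).
\end{equation}
Indeed, for $a\in I'$ we have $|\db W_a|\le C\delta$, and the higher derivatives of $W_a$ are $O((\delta\sqrt k)^{-1})$. For $a\in I''$ we have $dW_a=\OO(\delta^{1/(2p)})$.

We also have $R_a^{-1}\le\eps$. By Lemma \ref{model}, the curvature of the block is
\[
\chi(t_{a,j}-B)\,W_a^*\big(d^{\nabla^0}\!A_{a,j}\big)+\OO(\eps).
\]
It is $\OO(1)$, and its $(0,2)$-part is $\OO(\eps)$ by \eqref{W}. Where the differential of this block is not zero, its connection is the pullback of $\nabla^0+A_{a,j}$. So \eqref{W} also gives $v=\OO(1)$ and $\db v=\OO(\eps)$.

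It remains to count small eigenvalues. We have $vv^*+v^*v\ge c$ on the blocks with $t_{a,j}\le-B-1$. The same holds on the blocks with $t_{a,j}\ge B+2$, unless $y_{a,j}$ is within distance $1$ of $W_a$. By the choice of the $y_{a,j}$, there are boundedly many such exceptions at each point. The remaining blocks are also bounded in number.
\end{proof}

\subsection{Sixth step: from complexes to bundles of bounded rank}

We need peak sections with estimates independent of the rank. The method is the usual one; see \cite{Do1,MM}.

\begin{lemma}\label{peak}
Let $E$ be an $\eps$-holomorphic bundle, of any rank, and let $\eta>0$. For every sufficiently large fixed $m$ there is $\kappa>0$ with the following property. For large $k$ and every $x\in X$ there is a linear map $S_x:(E\otimes L^m)_x\to C^\infty(X,E\otimes L^m)$ such that
\[
|\nabla^jS_x|\le C_je^{-\kappa r_x},\qquad|\nabla^j\db S_x|\le C_j\eps\,e^{-\kappa r_x}\qquad(j\ge0).
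\]
Moreover $|S_x-e^{-\pi r_x^2/2}\,\mathrm{Id}|\le\eta$ on $\{r_x\le3\}$, in the radial trivialization. Here the norms, and the distance $r_x$ from $x$, refer to $g_{mk}$.
\end{lemma}

\begin{proof}
Work in the metric $g_{mk}$. As $m,k\to\infty$, the curvatures of $E$ and $X$, the tensor $\nabla J$ and the form $\frac i{2\pi}F_{L^m}-mk\omega$ tend to zero with all their derivatives. Let $\Box=\db\db^*+\db^*\db$ act on forms of type $(0,1)$ or $(0,2)$ with values in $E\otimes L^m$. The Bochner--Kodaira formula writes $\Box$ as $(\nabla^{0,1})^*\nabla^{0,1}$ plus a positive constant, up to a first order operator whose coefficients tend to zero. Integration by parts gives $\|\nabla u\|\le C\|\nabla^{0,1}u\|+C\|u\|$. Hence $\Box\ge c$ for large $m,k$.

If $|d\psi|\le2\kappa$, conjugation by $e^\psi$ changes the real part of the quadratic form of $\Box$ by at most $C\kappa^2\|u\|^2$. So $\|e^\psi u\|\le C\|e^\psi\Box u\|$ for a small fixed $\kappa<1/2$. Combine this with interior elliptic estimates on unit balls and with the polynomial growth of volumes. For $\kappa'\in\{\kappa,2\kappa\}$ and $\kappa''>\kappa'$ we obtain
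\begin{equation}\label{agmon}
\sup e^{\kappa'r_x}|\nabla^ju|\le C_j\max_{i\le j+n+1}\sup e^{\kappa''r_x}|\nabla^i\Box u| .
\end{equation}
The constants depend neither on $m$ nor on the rank. Indeed, in a radial gauge $\Box$ has scalar principal part and its other coefficients are bounded in operator norm, while the $L^2$ estimates and the Sobolev inequality hold for functions with values in a Hilbert space.

For a unit vector $e$ in the fibre at $x$, let $s$ be $e^{-\pi r_x^2/2}e$ in the radial trivialization, cut off at a large fixed radius. This Gaussian is holomorphic in the flat model. So we can make $e^{r_x}|\nabla^i\db s|$ as small as we like for $i\le n+2$, by taking the radius and then $m,k$ large. Put
\[
u=\Box^{-1}\db s,\qquad S_xe=s-\db^*u .
\]
By \eqref{agmon}, $\db^*u$ is as small as we like, and all derivatives of $u$ and $S_xe$ are $O(e^{-2\kappa r_x})$. Finally,
\[
\db S_xe=\db^*\db u,\qquad \Box\,\db u=\db^2S_xe+\db^*\db^2u .
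\]
The operator $\db^2$ is the sum of $F^{0,2}\wedge\cdot$ and a first order operator coming from the Nijenhuis tensor. Its coefficients are $\OO(\eps)$. Applying \eqref{agmon} to $\db u$ gives the estimate for $\db S_x$.
\end{proof}

Fix a maximal $1$-separated set $\Gamma$ in $(X,g_{mk})$. For each $D\ge1$ it can be divided into at most $CD^{2n}$ subsets $\Gamma_i$, each of which is $D$-separated. The sums $\sum_{x\in\Gamma}e^{-\kappa r_x}$ are uniformly bounded. For $x\in\Gamma_i$ we have
\begin{equation}\label{tail}
\sum_{x'\in\Gamma_i,\ x'\ne x}e^{-\kappa r_{x'}}\le Ce^{-\kappa D/2}\qquad\text{on }\{r_x\le3\}.
\end{equation}

\begin{lemma}\label{gen}
Let $v:E'\to E$ be an $\eps$-holomorphic homomorphism between $\eps$-holomorphic bundles. Assume that $vv^*$ has at most $\nu$ eigenvalues smaller than $c$ at each point. For every large fixed $m$ there are an integer $N_1$ and an $\eps$-holomorphic homomorphism $\phi:(L^{-m})^{\oplus N_1}\to E$ with $vv^*+\phi\phi^*\ge c'>0$.
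\end{lemma}

\begin{proof}
For $x\in\Gamma$, identify $L_x^m$ unitarily with $\C$. Choose $e_x:\C^\nu\to E_x$ such that $e_xe_x^*$ is the spectral projection of $vv^*(x)$ for $[0,c)$. Put
\[
\phi_i=\sum_{x\in\Gamma_i}S_xe_x,\qquad\phi=(\phi_i)_i .
\]
This homomorphism is $\eps$-holomorphic by Lemma \ref{peak}. Any point $y$ is within distance $1$ of a point $x$ in some $\Gamma_i$. In the radial trivializations centred at $x$,
\[
|v(y)-v(x)|\le Cm^{-1/2},\qquad
|\phi_i(y)-e^{-\pi r_x(y)^2/2}e_x|\le\eta+Ce^{-\kappa D/2},
\]
where the first constant does not depend on $m$. We also have $v(x)v(x)^*+e^{-\pi}e_xe_x^*\ge\min(c,e^{-\pi})$. It suffices to take $\eta$ small, then $m$ large, then $D$ large.
\end{proof}

\begin{lemma}\label{ker}
Let $\phi:E\to E'$ be an $\eps$-holomorphic homomorphism between $\eps$-holomorphic bundles, with $\phi\phi^*\ge c$. Then $\ker\phi$, with the induced connection, is $\eps$-holomorphic. An $\eps$-holomorphic homomorphism into $E$ with values in $\ker\phi$ is $\eps$-holomorphic as a map into $\ker\phi$.
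\end{lemma}

\begin{proof}
The projection onto the kernel is $P=1-\phi^*(\phi\phi^*)^{-1}\phi=\OO(1)$. The second fundamental form is
\[
\beta=-\phi^*(\phi\phi^*)^{-1}(\nabla\phi)P .
\]
So $\beta=\OO(1)$ and $\beta^{0,1}=\OO(\eps)$. The curvature of the kernel differs from $PFP$ by $\beta^*\wedge\beta$, whose $(0,2)$-part contains the factor $\beta^{0,1}$. The last assertion holds because the induced connection is $P\nabla$.
\end{proof}

\begin{proposition}\label{syz}
The class of an $\eps$-coherent complex is represented by an $\eps$-holomorphic bundle of bounded rank.
\end{proposition}

\begin{proof}
First, both $[L^{-m}]$ and $-[L^{-m}]$ are so represented when $m$ is large. Indeed, Lemma \ref{gen} for the map $0\to\C$ gives a uniformly surjective map $\C^{N_1}\to L^m$. The dual of its kernel represents $-[L^{-m}]$.

We now use induction on the length $q$. If $q=0$, the bundle $E^0$ has rank at most $\nu$. If $q\ge1$, apply Lemma \ref{gen} to $v:E^{q-1}\to E^q$. We get $\phi:G=(L^{-m})^{\oplus N_1}\to E^q$. Let $E'$ be the kernel of $(v,\phi):E^{q-1}\oplus G\to E^q$. By Lemma \ref{ker},
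\[
0\to E^0\to\cdots\to E^{q-2}\to E'\to0
\]
is a complex of $\eps$-holomorphic bundles and homomorphisms. Its class differs from the original class by $\pm[G]$.

The operator $vv^*+v^*v$ has not changed in degrees at most $q-2$. On $E'$ its quadratic form is $(x,y)\mapsto|v^*x|^2$. Impose the conditions that $y=0$ and that $x$ is orthogonal to the eigenvectors of the old operator with eigenvalue less than $c$. They define a subspace of $E'$ of codimension at most $N_1+\nu$. On this subspace $vx=0$, and hence $|v^*x|^2\ge c|x|^2$. By the min-max principle the shorter complex is $\eps$-coherent, which completes the induction.
\end{proof}

\subsection{Seventh step: end of the proof of Theorem \ref{main}}

Assume (A), and define $\eps$ by \eqref{eps}. For each $p$, apply Propositions \ref{glue}, \ref{complex} and \ref{syz} to $\alpha_p$. Let $E$ be the sum of the $n$ bundles so obtained. It is $\eps$-holomorphic and has bounded rank. By Proposition \ref{glue}(ii), \eqref{par2} and \eqref{eps},
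\[
\|\ch_j(\xi_k-[E])\|\le C(\eps_k\sqrt k)^{2j}\qquad(j\ge1).
\]
By Lemma \ref{slow}, $\xi_k-[E]$ is represented by an $\eps$-holomorphic bundle of rank $n+1$. We add this bundle to $E$, and then add a trivial bundle to make the rank constant. This proves (B) and the last assertion of the theorem.

Assume (B). The closed real Chern--Weil forms $k^{-p}\ch_p(F)$ are uniformly bounded, because the rank is fixed. Their components of type other than $(p,p)$ contain a factor $F^{0,2}$ or its adjoint, so they tend uniformly to zero. A weak-$*$ limit in $L^\infty$ is a closed form of type $(p,p)$ in the class $\alpha_p$. This proves (A). \hfill$\Box$

\section{Symplectic submanifolds in Hodge classes}

A section is called \emph{$\eta$-transverse} if its covariant derivative has a right inverse of norm at most $\eta^{-1}$ wherever the section has norm less than $\eta$. After a perturbation of $C^1$-norm at most $\eta/2$, it is still $\eta/2$-transverse. We use the following local result of Donaldson \cite[Theorem~12]{Do2}; see also \cite{Au2}.

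\begin{lemma}[Donaldson]\label{sard}
For given $d,d'$ there is an integer $Q$ with the following property. Let $0<\beta<1/4$ and $\eta=\beta|\log\beta|^{-Q}$. Let $f$ be a smooth map from the ball of radius $11/10$ in $\C^d$ to $\C^{d'}$, with $|f|\le1$ and $|\db f|,|\nabla\db f|\le\eta$. Then there is $w\in\C^{d'}$ with $|w|\le\beta$ such that $f-w$ is $\eta$-transverse on the unit ball.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{cycles}]
Choose $\xi_k$ whose Chern character in positive degrees is
\[
\frac{(-1)^{p-1}}{(p-1)!}\,k^p\alpha+O(1).
\]
If $\alpha$ is rational and $k$ is sufficiently divisible, we take the error term to be zero. Theorem \ref{main} gives an $\eps$-holomorphic bundle $E$, with $\eps=O(k^{-\gamma})$. We may assume that its fixed rank $r$ is larger than $p$. Newton's formulas give $c_j(E)=O(1)$ for $j<p$, and $c_p(E)=k^p\alpha+O(1)$.

Fix $m$ as in Lemma \ref{peak}, with $\eta$ so small that $S_x$ has a bounded inverse on $\{r_x\le3\}$. Put $V=E\otimes L^m$, $e=r-p$ and $N=\binom rpm^p$. Then
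\begin{equation}\label{cp}
c_p(V)=\sum_{j=0}^p\binom{r-j}{p-j}c_j(E)\,c_1(L^m)^{p-j}=k^p(\alpha+N[\omega]^p)+O(k^{p-1}),
\end{equation}
with no error term in the rational case described in (B).

For $l=1,2$, a homomorphism $s:\C^{e+1}\to V$ induces a section $s^{(l)}$ of $\Hom(\mathcal S,V)$ over $X\times\Gr(l,e+1)$, where $\mathcal S$ is the tautological bundle. We construct an $\eps$-holomorphic $s$ for which both sections are $\eta$-transverse, with $\eta>0$ independent of $k$. We follow the iteration of \cite{Do1}.

Cover each Grassmannian by finitely many sets of the form
\[
U=\{\text{graphs of }u:S_0\to S_0^\perp,\ |u|\le1\}.
\]
For $x\in\Gamma$, represent $s^{(l)}$ in normal coordinates centred at $x$ by the function
\[
f(y,u)=S_x(y)^{-1}s(y)(1+u)\in\Hom(S_0,V_x).
\]
If $s$ is $\eps$-holomorphic, then $\db f$ and its derivatives are $O(\eps)$ for the standard complex structure, on the ball of radius $11/5$. Subtracting $S_x\,w\,\mathrm{pr}_{S_0}$ from $s$ subtracts the constant $w$ from $f$. So Lemma \ref{sard}, rescaled by a factor $2$, gives transversality on $\{r_x\le1\}\times U$.

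List all pairs $(U,\Gamma_j)$, for both Grassmannians. There are at most $CD^{2n}$ of them. Start from $s=0$. At the $i$-th step apply Lemma \ref{sard}, with $\beta=\beta_i$, at each point of the corresponding set $\Gamma_j$, and make all these perturbations at once. We take $\beta_1$ small and
\[
\eta_i=\beta_i|\log\beta_i|^{-Q},\qquad\beta_{i+1}=c_0\eta_i,
\]
where $c_0$ is small and independent of $D$. The $i$-th perturbation has $C^1$-norm at most $C\beta_i$. Hence $|f|\le1$ throughout, and the steps after the $i$-th change $s$ by at most $Cc_0\eta_i$ in total. By \eqref{tail}, the other points treated at step $i$ contribute at most $C\beta_ie^{-\kappa D/2}$ near $x$. Thus a fixed fraction of the transversality obtained at step $i$ survives, provided that
\[
|\log\beta_i|^Q\le c\,e^{\kappa D/2}.
\]
The recursion gives $|\log\beta_i|\le Ci^2\le CD^{4n}$. So this condition holds at every step if $D$ is a large fixed number. For large $k$, the hypothesis on $\db f$ also holds at each of these finitely many steps. This constructs $s$.

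Let $Z_k\subset X\times\PP^e$ be the zero set of $s^{(1)}$. It is a submanifold of real dimension $2(n+e-r)=2(n-p)$. Along $Z_k$, the derivative of $s^{(1)}$ has a bounded right inverse, and its antilinear part is $O(\eps)$. The second derivative is bounded. This proves (A), and shows that $Z_k$ is symplectic for large $k$, with the orientation given by the section. Its class is $c_r(V\otimes\mathcal S^*)$, whose integral over $\PP^e$ is $c_p(V)$. So (B) follows from \eqref{cp}.

Suppose now that $n\le2p+1$. The rank $2r$ of $\Hom(\mathcal S,V)$ over $X\times\Gr(2,e+1)$ exceeds the complex dimension $n+2(e-1)$ of the base. Transversality therefore means that $|s^{(2)}|\ge\eta$ everywhere. If $(x,[a])\in Z_k$ and $|a|=1$, it follows that
\[
|s(x)\dot a|\ge c|\dot a|\qquad\text{for all }\dot a\perp a .
\]
In particular the projection $Z_k\to X$ is injective. A tangent vector $(\dot x,\dot a)$ to $Z_k$ satisfies $(\nabla_{\dot x}s)a+s\dot a=0$, so $|\dot a|\le C|\dot x|_{g_k}$. The projection is thus an embedding, and the tangent spaces of its image are within $O(\eps)$ of complex subspaces.

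Along the image, split $TX$ into the tangent space and its $\omega$-orthogonal. On each summand take the compatible complex structure determined by $\omega$ and $g$ through polar decomposition. This construction is smooth in the subspace and returns $J$ on complex subspaces. The result is therefore within $O(\eps)$ of $J$. Compatible structures near $J$ are parametrized by small sections of a vector bundle, so a cut-off extends it to $X$ with the same bound. This proves (C).
\end{proof}

\begin{proof}[Proof of Corollary \ref{hodge}]
If $\alpha$ is a Hodge class, apply parts (B) and (C) of Theorem \ref{cycles}.

Conversely, let $Z$ be $J'$-holomorphic, with $|J'-J|<\eta$ and $[Z]=t(\alpha+N[\omega]^p)$ for some $t>0$. Let $\phi$ be a closed form of degree $2(n-p)$ with no component of type $(n-p,n-p)$. Then $|\int_Z\phi|\le C\eta\int_Z\omega^{n-p}$, and $\omega^p\wedge\phi=0$. Dividing by $t$ gives
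\[
\Big|\int_X\alpha\wedge\phi\Big|\le C\eta\int_X(\alpha+N\omega^p)\wedge\omega^{n-p}.
\]
Since $N$ is fixed and $\eta$ is arbitrary, the left-hand side vanishes. By the Hodge decomposition, $\alpha$ is of type $(p,p)$.
\end{proof}

\begin{thebibliography}{CDMW}
\bibitem[Au1]{Au1} D. Auroux, \emph{Asymptotically holomorphic families of symplectic submanifolds}, Geom. Funct. Anal. 7 (1997), 971--995.
\bibitem[Au2]{Au2} D. Auroux, \emph{Estimated transversality in symplectic geometry and projective maps}, in Symplectic Geometry and Mirror Symmetry (Seoul, 2000), World Scientific, 2001, 1--30.
\bibitem[BSW]{BSW} J.-M. Bismut, S. Shen, Z. Wei, \emph{Coherent Sheaves, Superconnections, and Riemann--Roch--Grothendieck}, Progr. Math. 347, Birkhäuser, 2023.
\bibitem[Bla]{Bla} B. Blackadar, \emph{$K$-Theory for Operator Algebras}, second edition, Cambridge University Press, 1998.
\bibitem[Blo]{Blo} J. Block, \emph{Duality and equivalence of module categories in noncommutative geometry}, CRM Proc. Lecture Notes 50 (2010), 311--339.
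\bibitem[CDMW]{CDMW} G. Chambers, D. Dotterrer, F. Manin, S. Weinberger, \emph{Quantitative null-cobordism}, J. Amer. Math. Soc. 31 (2018), 1165--1203.
\bibitem[De]{De} J.-P. Demailly, \emph{Complex Analytic and Differential Geometry}, online book.
\bibitem[Do1]{Do1} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996), 666--705.
\bibitem[Do2]{Do2} S. K. Donaldson, \emph{Lefschetz pencils on symplectic manifolds}, J. Differential Geom. 53 (1999), 205--236.
\bibitem[EG]{EG} H. Edelsbrunner, D. Grayson, \emph{Edgewise subdivision of a simplex}, Discrete Comput. Geom. 24 (2000), 707--719.
\bibitem[KM]{KM} J.-L. Koszul, B. Malgrange, \emph{Sur certaines structures fibrées complexes}, Arch. Math. 9 (1958), 102--109.
\bibitem[Lae]{Lae} L. Laeng, \emph{Estimations spectrales asymptotiques en géométrie hermitienne}, thesis, Grenoble, 2002.
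\bibitem[Law]{Law} H. B. Lawson, \emph{The stable homology of a flat torus}, Math. Scand. 36 (1975), 49--73.
\bibitem[Lê]{Le} H. V. Lê, \emph{Realizing homology classes by symplectic submanifolds}, arXiv:math/0505562.
\bibitem[MM]{MM} X. Ma, G. Marinescu, \emph{Holomorphic Morse Inequalities and Bergman Kernels}, Progr. Math. 254, Birkhäuser, 2007.
\bibitem[Ma]{Ma} F. Manin, \emph{Plato's cave and differential forms}, Geom. Topol. 23 (2019), 3141--3202.
\bibitem[MP]{MP} R. Melrose, P. Piazza, \emph{Families of Dirac operators, boundaries and the $b$-calculus}, J. Differential Geom. 46 (1997), 99--180.
\bibitem[MPS]{MPS} V. Muñoz, F. Presas, I. Sols, \emph{Almost holomorphic embeddings in Grassmannians with applications to singular symplectic submanifolds}, J. Reine Angew. Math. 547 (2002), 149--189.
\bibitem[Pa]{Pa} N. Pali, \emph{Faisceaux $\db$-cohérents sur les variétés complexes}, preprint, 2003; Math. Ann. 336 (2006), 571--615.
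\bibitem[Po]{Po} D. Popovici, \emph{Transcendental Kähler cohomology classes}, Publ. Res. Inst. Math. Sci. 49 (2013), 313--360.
\bibitem[Se]{Se} J.-P. Serre, \emph{Groupes d'homotopie et classes de groupes abéliens}, Ann. of Math. 58 (1953), 258--294.
\bibitem[Th]{Th} R. P. Thomas, \emph{Nodes and the Hodge conjecture}, J. Algebraic Geom. 14 (2005), 177--185.
\bibitem[Vo]{Vo} C. Voisin, \emph{A counterexample to the Hodge conjecture extended to Kähler varieties}, Int. Math. Res. Not. 2002, no.~20, 1057--1075.
\end{thebibliography}

\end{document}
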